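\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Rn}{\mathbb R^{n+1}}
\newcommand{\HH}{\mathcal H^n}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A geometric characterization for the two-phase problem]{The two-phase problem for harmonic and elliptic measure: quantitative connectivity, joint big pieces, and a geometric characterization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{31B15, 28A75, 35R35, 42B20, 42B37}
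\keywords{Harmonic measure, elliptic measure, two-phase problem, chord-arc domain, single layer potential.}

\begin{abstract}
Let $\Omega_1,\Omega_2\subset\Rn$, $n\ge2$, be disjoint domains with the capacity density condition. Let $\omega_1,\omega_2$ be their harmonic measures, or their elliptic measures for a symmetric H\"older continuous matrix. Assuming no quantitative connectivity, doubling, or Ahlfors regularity, we prove:
\begin{enumerate}
\item Up to an error $\ve$, the common part $\omega_1\wedge\omega_2$ lies on the shared boundary of two chord-arc subdomains which contain the poles. Their constants depend only on $\ve$ and structural data.
\item An $A_\infty$-type condition between $\omega_1$ and $\omega_2$ holds at all scales if and only if the domains have joint big pieces of chord-arc subdomains.
\end{enumerate}
Such a characterization was previously available for complementary NTA domains. It shows that quantitative mutual absolute continuity does not depend on the operator and is invariant under bi-Lipschitz maps.
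\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{History and state of the art}
The two-phase problem asks when the harmonic measures of two disjoint domains can charge the same sets. In the plane the answer, in terms of tangent points, is due to Bishop, Carleson, Garnett and Jones \cite{BCGJ} and Bishop \cite{Bi}. In higher dimensions, work of Kenig, Preiss and Toro \cite{KPT} and Azzam, Mourgoglou and Tolsa \cite{AMT17} led to the following theorem of Azzam, Mourgoglou, Tolsa and Volberg \cite{AMTV}.

\begin{known}
If the harmonic measures of two disjoint domains in $\Rn$ are mutually absolutely continuous on a set $E$, then both are equivalent to $\HH$ on an $n$-rectifiable subset of $E$ of full harmonic measure.
\end{known}

Quantitative versions involve connectivity as well as rectifiability. This is well understood for the one-phase problem. On Ahlfors regular boundaries, the weak-$A_\infty$ property of harmonic measure forces uniform rectifiability \cite{HLMN}, but the converse is false. The exact condition was found by Azzam, Hofmann, Martell, Mourgoglou and Tolsa \cite{AHMMT}.

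\begin{known}\label{known:B}
For an open set with Ahlfors regular boundary and interior corkscrews, harmonic measure is in weak-$A_\infty$ with respect to surface measure if and only if the set has interior big pieces of chord-arc domains.
\end{known}

For two phases, the closest result is that of Azzam, Mourgoglou and Tolsa \cite{AMT20}, which we summarize as follows.

\begin{known}\label{known:C}
Let $\Omega_1,\Omega_2$ be disjoint domains with the capacity density condition.
\begin{enumerate}[(i)]
\item Let $B$ be a ball centered on $\partial\Omega_1\cap\partial\Omega_2$, with poles in $\frac14B$. Suppose that $\omega_1(X)\le\ve\,\omega_1(B)$ implies $\omega_2(X)\le\ve'\omega_2(2B)$ for $X\subset B$, where $\ve'$ is small enough. Then a uniformly rectifiable set carries a definite part of both measures in $B$.
\item If $\Omega_1,\Omega_2$ are complementary NTA domains, then $\omega_2\in A_\infty(\omega_1)$ if and only if they have joint big pieces of chord-arc subdomains.
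\end{enumerate}
\end{known}

Elliptic versions of part (i) are due to Merlo, Mourgoglou and Puliatti \cite{MMP}. Finer results in the NTA setting can be found in \cite{PT}.

\subsection{Motivation and setting}
Part (i) of Theorem \ref{known:C} has no converse. A screen with a tiny hole, placed around one pole, makes the two measures almost singular, however flat the common boundary is. Part (ii) assumes from the start the connectivity that is missing in this example. We solve here the problem of finding a geometric characterization without that assumption, that is, a two-phase counterpart of Theorem \ref{known:B}. To our knowledge this was open also for the Laplacian.

Throughout, $n\ge2$ and $L=-\operatorname{div}(A\nabla)$, where $A$ is a real symmetric matrix such that, for some $\Lambda\ge1$ and $\beta\in(0,1)$,
\begin{equation}\label{eq:A}
\Lambda^{-1}|\xi|^2\le A(x)\xi\cdot\xi\le\Lambda|\xi|^2,\qquad |A(x)-A(y)|\le\Lambda|x-y|^\beta .
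\end{equation}
A domain $\Omega$ has the \emph{capacity density condition} (CDC) if the Newtonian capacity of $\overline B(\xi,t)\setminus\Omega$ is at least $c\,t^{n-1}$ for all $\xi\in\partial\Omega$ and $0<t<\diam\partial\Omega$.

We write $\delta_D(y)=\dist(y,\partial D)$. The quasihyperbolic distance $k_D(y,y')$ is the infimum of $\int ds/\delta_D$ over curves from $y$ to $y'$ in $D$. A bounded domain $D$ is \emph{$M$-chord-arc} if, for $\xi\in\partial D$, $0<t<\diam D$ and $y,y'\in D$:
\begin{enumerate}[(C1)]
\item both $B(\xi,t)\cap D$ and $B(\xi,t)\setminus\overline D$ contain a ball of radius $t/M$;
\item $k_D(y,y')\le M\log\bigl(2+|y-y'|/\min\{\delta_D(y),\delta_D(y')\}\bigr)$;
\item $M^{-1}t^n\le\HH(\partial D\cap B(\xi,t))\le Mt^n$.
\end{enumerate}
Condition (C2) is the Harnack chain condition.

Let $\Omega_1,\Omega_2$ be disjoint CDC domains and let $x_i\in\Omega_i$ satisfy
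\begin{equation}\label{eq:r}
r:=|x_1-x_2|\le r_*:=\min\{1,\diam\partial\Omega_1,\diam\partial\Omega_2\}.
\end{equation}
For constant $A$, the entry $1$ can be omitted by scaling. We denote by $\omega_i$ the elliptic measure of $L$ in $\Omega_i$ with pole $x_i$. The \emph{common part} $\omega_1\wedge\omega_2$ is the largest measure below both $\omega_1$ and $\omega_2$.

\begin{definition}
An \emph{$M$-pair} for $(x_1,x_2)$ consists of two $M$-chord-arc domains $D_1,D_2$ with
\[
B(x_i,r/M)\subset D_i\subset\Omega_i\cap B(x_i,Mr),\qquad \HH(\partial D_1\cap\partial D_2)\ge r^n/M .
\]
\end{definition}

\subsection{Main results I: Chord-arc subdomains that carry the common part}
Our first theorem needs information at a single pair of poles only.

\begin{theorem}\label{thm:structure}
For each $\ve>0$ there is $M$, depending only on $\ve,n,\Lambda,\beta$ and the CDC constant, with the following property. If $\|\omega_1\wedge\omega_2\|\ge2\ve$, then there are an $M$-pair $D_1,D_2$ for $(x_1,x_2)$ and a compact set $G\subset\partial D_1\cap\partial D_2$ such that
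\[
(\omega_1\wedge\omega_2)(\Rn\setminus G)\le\ve,\qquad M^{-1}\HH|_G\le r^n\omega_i|_G\le M\,\HH|_G .
\]
\end{theorem}

The CDC cannot be dropped. Take two complementary half-spaces, and remove from one of them a discrete set which accumulates very densely on the boundary. The harmonic measures do not change, but no $M$-pair survives.

\subsection{Main results II: The geometric characterization}

\begin{theorem}\label{thm:single}
The following are equivalent. The constant in each depends only on the other one and on $n,\Lambda,\beta$ and the CDC constant.
\begin{enumerate}[(a)]
\item $\|\omega_1\wedge\omega_2\|\ge\delta$ for some $\delta>0$.
\item There is an $M$-pair for $(x_1,x_2)$.
\end{enumerate}
\end{theorem}

Applying this at all locations and scales gives the counterpart of Theorem \ref{known:B}. No smallness of $\ve'$ is required.

\begin{theorem}\label{thm:all}
Let $\Omega_1,\Omega_2$ be disjoint CDC domains, and let $B$ range over the balls centered on $\partial\Omega_1\cap\partial\Omega_2$ with $r(B)\le r_*$. The following are equivalent.
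\begin{enumerate}[(a)]
\item There are $c,\ve,\ve'\in(0,1)$ such that every $B$ has points $x_i\in\Omega_i\cap\frac14B$ with $\delta_{\Omega_i}(x_i)\ge c\,r(B)$ for which
\[
\omega_1(X)\le\ve\,\omega_1(B)\ \Longrightarrow\ \omega_2(X)\le\ve'\omega_2(B)\qquad\text{for all Borel }X\subset B .
\]
\item \emph{(Joint big pieces.)} There is $M$ such that every $B$ contains $M$-chord-arc domains $D_i\subset\Omega_i$ with $\HH(\partial D_1\cap\partial D_2)\ge r(B)^n/M$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
If condition \textup{(a)} of Theorem \ref{thm:all} holds for one matrix satisfying \eqref{eq:A}, then it holds for all of them. It is also preserved when a bi-Lipschitz map of $\Rn$ is applied to the domains.
\end{corollary}

The proof of Theorem \ref{thm:structure} has two parts. The first is a lower bound for the density on most of the common part. We find a ball in which a combination $u$ of the two Green functions is nearly a solution, down to the scales at which the density has dropped. A weak $(1,1)$ estimate for the gradient of the single layer potential then prevents $\nabla u$, and hence the density, from dropping. The $L^2$ bound behind this estimate comes from a big pieces $Tb$ theorem. We do not use the rectifiability criterion of \cite{GT}, on which \cite{AMTV,AMT20} rely.

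The second part is the construction of the subdomains. Where the density is bounded below, the Alt--Caffarelli--Friedman formula \cite{ACF} allows only boundedly many non-flat scales. This fact gives the Harnack chains, because a second branch of one phase would be confined to thin slabs. It also gives the Ahlfors regularity of the new boundaries.

Several ingredients are borrowed. Bounding densities by the monotonicity formula goes back to \cite{KPT,AMT17}, and using its small increments to detect flatness is central in \cite{AKN}. Paths in superlevel sets of the Green function appear in \cite{AH,AHMMT}. Domains built from enlarged Whitney cubes are as in \cite{HM}, and random dyadic grids are as in \cite{NTV}. Some steps use compactness, so we obtain no explicit value of $M$.

\subsection{Outline of the paper}
\emph{Section \ref{sec:prelim}} states the results that we quote. In \emph{Section \ref{sec:flat}} we count non-flat balls, and in \emph{Section \ref{sec:density}} we bound the density from below. The subdomains are built in \emph{Section \ref{sec:cad}}. The main theorems are deduced in \emph{Section \ref{sec:proofs}}.

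\section{Preliminaries and notation}\label{sec:prelim}

\subsection{General notation}
\begin{itemize}
\item Balls are open. The radius of $B$ is $r(B)$, $\lambda B$ is its concentric dilate, and $B_t=B(0,t)$.
\item A number is \emph{dyadic} if it is an integer power of $2$. The side length of a cube $I$ is $\ell(I)$.
\item A constant is \emph{admissible} if it depends only on $n,\Lambda,\beta$, the CDC constant and $\ve$. Unless we say otherwise, the constants in $\lesssim$ and $\approx$ are admissible.
\end{itemize}

\subsection{Elliptic measure, Green's function, and monotonicity formula}
The next lemma is standard. See \cite[Chapters 6 and 11]{HKM}, \cite[Section 2]{AGMT} and \cite{AH}.

\begin{lemma}
Let $\Omega$ be a CDC domain, let $p\in\Omega$, and let $u$ be the Green function with pole $p$, extended by zero. Then $\{u>0\}=\Omega$ and $u\lesssim|\cdot-p|^{1-n}$. Away from $p$, the function $u$ is continuous and locally in $W^{1,2}$, and $Lu=-\omega^p$. Moreover
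\begin{equation}\label{eq:upper}
\omega^p(B(y,t))\lesssim t^{n-1}\sup_{B(y,2t)}u\qquad\text{if }p\notin B(y,2t).
\end{equation}
There is $\alpha>0$ such that, for $\xi\in\partial\Omega$, $4t<\diam\partial\Omega$ and $p\notin B(\xi,4t)$,
\begin{gather}
|u(y)-u(y')|\lesssim(|y-y'|/t)^\alpha\sup_{B(\xi,2t)}u\qquad\text{for }y,y'\in B(\xi,t),\label{eq:holder}\\
t^{n-1}\sup_{B(\xi,t)}u\lesssim\omega^p(B(\xi,4t)).\label{eq:lower}
\end{gather}
Finally, for $\xi\in\partial\Omega$, $y\in\Omega$ and $t>0$,
\begin{equation}\label{eq:tail}
\omega^y(\partial\Omega\setminus B(\xi,t))\lesssim(|y-\xi|/t)^\alpha,
\end{equation}
and $\omega^y(B(\xi,t))\gtrsim1$ if $2|y-\xi|\le t\le\diam\partial\Omega$.
\end{lemma}

\begin{theorem}\label{thm:ACF}
Let $A$ satisfy \eqref{eq:A} and $A(0)=\mathrm{Id}$. Let $v_1,v_2\in W^{1,2}\cap C(B_R)$ be non-negative subsolutions with $v_1v_2=0$. Suppose that $\sup_{B_s}v_i\le C(s/t)^\alpha\sup_{B_t}v_i$ for $s<t\le R$, and put
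\[
J(t)=\prod_{i=1}^2\frac1{t^2}\int_{B_t}\frac{|\nabla v_i(y)|^2}{|y|^{n-1}}\,dy .
\]
Then $e^{C't^\beta}J(t)$ is non-decreasing, with $C'=C'(n,\Lambda,\beta,C,\alpha)$.

If $v_1,v_2\ge0$ are continuous and subharmonic in $\Rn$, $v_1v_2=0$, $v_i(0)=0$, and $J$ is a positive constant, then $v_1=a_1(y\cdot e)^+$ and $v_2=a_2(y\cdot e)^-$ for a unit vector $e$ and some $a_i>0$.
\end{theorem}

The first assertion is from \cite[Theorem 1.5]{AGMT}, and the second from \cite[Theorem 2.9]{PSU}. The next result is due to David and Jerison \cite{DJ} and Semmes \cite{Se} for the Laplacian. For \eqref{eq:A} it is the $A_\infty$ property in chord-arc domains under a Carleson condition on the oscillation of the coefficients; see \cite{HMMTZ}.

\begin{theorem}\label{thm:DJ}
Let $D$ be $M$-chord-arc, with $B(p,r/M)\subset D\subset B(p,Mr)$ and $r\le1$. If $X\subset\partial D$ is Borel and $\HH(X)\ge r^n/(2M)$, then $\omega_D^p(X)\ge c(n,\Lambda,\beta,M)>0$.
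\end{theorem}

\subsection{The gradient of the single layer potential}
Let $\Gamma$ be the fundamental solution of $L$, and let $\mathcal K(x,y)=\nabla_1\Gamma(x,y)$. For $x,y$ in a fixed ball we have (see \cite{GW})
\[
|\Gamma|\lesssim|x-y|^{1-n},\qquad|\nabla_1\Gamma|+|\nabla_2\Gamma|\lesssim|x-y|^{-n},\qquad|\nabla_1\nabla_2\Gamma|\lesssim|x-y|^{-n-1}.
\]
By Schauder estimates, $\mathcal K$ is there an $n$-dimensional Calder\'on--Zygmund kernel with H\"older exponent $\beta$. For a finite signed measure $\nu$ on $B_4$, set $P\nu=\int\Gamma(\cdot,y)\,d\nu(y)$ and
\[
T_*\nu(x)=\sup_{t>0}\Bigl|\int_{|x-y|>t}\mathcal K(x,y)\,d\nu(y)\Bigr|,\qquad\mathcal M\nu(x)=\sup_{t>0}\frac{|\nu|(B(x,t))}{t^n}.
\]

Let $\varphi_t$ be a standard mollifier supported in $B_t$. Put $\mathcal K_t(x,y)=(\varphi_t*\mathcal K(\cdot,y))(x)$, so that $\nabla(\varphi_t*P\nu)(x)=\int\mathcal K_t(x,y)\,d\nu(y)$. For $x\in B_1$, $y\in B_4$ and $t\le1$,
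\begin{equation}\label{eq:Kt}
\begin{split}
\bigl|\mathcal K_t(x,y)-\mathcal K(x,y)\chi_{\{|x-y|>t\}}\bigr|&\lesssim t^\beta(|x-y|+t)^{-n-\beta},\\
|\nabla_y\mathcal K_t(x,y)|&\lesssim(|x-y|+t)^{-n-1}.
\end{split}
\end{equation}
For $|x-y|>2t$ this follows from the kernel bounds. Otherwise one writes $\mathcal K_t(x,y)=\int\nabla\varphi_t(x-z)\Gamma(z,y)\,dz$. In particular, smooth and sharp truncations differ by at most $C\mathcal M\nu(x)$.

\begin{theorem}\label{thm:Tb}
Let $\sigma$ be a measure on $B_4$ with $\|\sigma\|\le C_0$. Let $Z$ be compact, with $\sigma(Z)\ge1/C_0$ and $\mathcal M\sigma+T_*\sigma\le C_0$ on $Z$. Then there are $C=C(n,\Lambda,\beta,C_0)$ and a Borel set $F\subset Z$ with $\sigma(F)\ge1/C$ such that
\begin{equation}\label{eq:weak}
\sigma\bigl(\{x\in F:T_*\nu(x)+\mathcal M\nu(x)>\lambda\}\bigr)\le C\|\nu\|/\lambda
\end{equation}
for all $\lambda>0$ and all finite signed measures $\nu$ on $B_4$.
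\end{theorem}

Indeed, the big pieces $Tb$ theorem, with $b=1$ and exceptional set $\Rn\setminus Z$, gives $F\subset Z$ such that $\sigma(F)\ge 1/C$ and the operator with kernel $\mathcal K$ is bounded on $L^2(\sigma|_F)$. For the Riesz kernel this is due to Nazarov, Treil and Volberg \cite{NTV}; see also \cite[Chapter 5]{To}. For variable coefficients it is \cite[Theorem 1.2]{MMP}. Since $\sigma|_F$ has growth of degree $n$, \eqref{eq:weak} is then the non-homogeneous weak type estimate for maximal operators \cite[Chapter 2]{To}.

\section{Densities and flat balls}\label{sec:flat}

In Sections \ref{sec:flat}--\ref{sec:cad} we work under the hypotheses of Theorem \ref{thm:structure}. After a translation and a dilation, which preserve \eqref{eq:A}, we have $x_1=0$ and $r=1$. Let $u_i$ be the Green function of $\Omega_i$ with pole $x_i$, extended by zero, and put
\[
\mu=\omega_1\wedge\omega_2,\qquad\sigma=\omega_1+\omega_2,\qquad\Theta(x,t)=t^{-n}\sigma(B(x,t)).
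\]

\subsection{The set of comparable masses}
We have $\delta_{\Omega_i}(x_i)\le1$, because the domains are disjoint. We also have $\delta_{\Omega_i}(x_i)\ge\kappa$ for an admissible $\kappa>0$. Indeed, suppose that $\xi\in\partial\Omega_1$ and $|\xi-x_1|<\kappa$. Then \eqref{eq:tail} and \eqref{eq:upper} give
\[
\|\mu\|\le\omega_1(\Rn\setminus B(\xi,\sqrt\kappa))+\omega_2(B(\xi,\sqrt\kappa))\lesssim\kappa^{\alpha/2}+\kappa^{(n-1)/2},
\]
which is impossible for small $\kappa$. The case $i=2$ is symmetric.

By Besicovitch's covering theorem, the points $x$ such that $\omega_1(B(x,t))>K\omega_2(B(x,t))$ for some $t\le1$ have $\omega_2$-measure at most $C/K$. The same holds with the indices exchanged. Together with \eqref{eq:tail}, this gives admissible $K,R$ and a compact set $E\subset\partial\Omega_1\cap\partial\Omega_2\cap B_R$ such that $\mu(\Rn\setminus E)\le\ve/2$ and
\begin{equation}\label{eq:ratio}
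K^{-1}\omega_2(B(x,t))\le\omega_1(B(x,t))\le K\omega_2(B(x,t)),\qquad x\in E,\ t\le1 .
\end{equation}
Set $a=8\Lambda$ and $r_0=\kappa/(100a^3)$.

For $x\in E$, let $S_x=A(x)^{1/2}$. By \eqref{eq:holder}, Theorem \ref{thm:ACF} applies to $v_i(y)=u_i(x+S_xy)$. Call the resulting functional $J(x,t)$. Then
\[
j(x,t)=\bigl(e^{C't^\beta}J(x,t)\bigr)^{1/4}
\]
is non-decreasing for $t\le ar_0$.

\begin{lemma}\label{lem:density}
For $x\in E$, $0<s\le t\le r_0$ and $i=1,2$,
\begin{gather}
\sup_{B(x,t)}u_i\lesssim t\,\Theta(x,4t),\qquad t\,\Theta(x,t)\lesssim\sup_{B(x,2t)}u_i,\label{eq:uTheta}\\
\Theta(x,t/a)\lesssim j(x,t)\lesssim\Theta(x,at),\label{eq:jTheta}\\
\Theta(x,s)\lesssim\Theta(x,t)\lesssim1 .\label{eq:mono}
\end{gather}
In particular, $\sigma(B)\lesssim r(B)^n$ for every ball $B$ that meets $E$.
\end{lemma}

\begin{proof}
The bounds \eqref{eq:uTheta} follow from \eqref{eq:lower}, \eqref{eq:upper} and \eqref{eq:ratio}.

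Test $Lu_i=-\omega_i$ with a cut-off for $B(x,t/a)$ and use Cauchy--Schwarz. This bounds $(t^{-n}\omega_i(B(x,t/a)))^2$ by a multiple of the $i$-th factor of $J(x,t)$. With \eqref{eq:ratio}, it gives the first inequality in \eqref{eq:jTheta}. Caccioppoli's inequality on dyadic annuli and \eqref{eq:holder} bound the same factor by $Ct^{-2}\sup_{B_{2t}}v_i^2$. With \eqref{eq:lower}, this gives the second inequality.

If $s\le t/a^2$, then $\Theta(x,s)\lesssim j(x,as)\le j(x,t/a)\lesssim\Theta(x,t)$. For $t/a^2<s\le t$ the inequality is trivial. Finally, $\Theta(x,r_0)\le2r_0^{-n}$.
\end{proof}

\subsection{Flat balls}

\begin{definition}
A ball $B$ of radius $t$ is \emph{$(b,\eta)$-flat} if there is an affine function $\pi$ with $|\nabla\pi|=1$ such that
\[
u_1\ge b\pi\ \text{ on }B\cap\{\pi\ge\eta t\},\qquad u_2\ge b|\pi|\ \text{ on }B\cap\{\pi\le-\eta t\}.
\]
It is \emph{$c$-thick} if it contains a point $x\in E$ with $\Theta(x,t)\ge c$.
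\end{definition}

The two regions in this definition lie in $\Omega_1$ and $\Omega_2$, respectively. Thus $|\pi|<\eta t$ on $E\cap B$. A ball of radius $t'$ contained in a $(b,\eta)$-flat ball of radius $t$ is $(b,\eta t/t')$-flat.

\begin{lemma}\label{lem:mass}
Let $B(y,t)$ be $(b,\eta)$-flat and meet $E$, with $t\le r_0$. If $100\eta t\le s\le t$ and $|\pi(y)|\le s/2$, then $\sigma(B(y,s))\gtrsim bs^n$.
\end{lemma}

\begin{proof}
Let $z$ be the projection of $y$ on $\{\pi=0\}$, and let $z^\pm=z\pm\frac s{50}\nabla\pi$. Then $u_1(z^+)\ge bs/50$ and $z^-\in\Omega_2$. So the segment $[z^-,z^+]$ contains a point $\xi\in\partial\Omega_1$. Apply \eqref{eq:lower} to $B(\xi,s/10)$.
\end{proof}

\begin{lemma}\label{lem:count}
Given $c>0$ there is $b=b(c)>0$, and given also $\eta>0$ there is $N=N(c,\eta)$, such that the following holds. If $x\in E$, $s\le r_0$ and $\Theta(x,s)\ge c$, then $B(x,t)$ is $(b,\eta)$-flat for all but $N$ dyadic radii $t\in[s,r_0]$. Both $b$ and $N$ may also depend on admissible constants.
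\end{lemma}

\begin{proof}
For $t\in[s,r_0]$ we have $\Theta(x,t)\gtrsim c$, and hence $\sup_{B(x,2t)}u_i\gtrsim ct$. Let $b$ be a small admissible multiple of $c$. We claim that there is $\tau=\tau(c,\eta)\in(0,r_0)$ such that $B(x,t)$ is $(b,\eta)$-flat whenever
\begin{equation}\label{eq:pinch}
s\le t\le\tau^2\quad\text{and}\quad j(x,t/\tau)\le(1+\tau)\,j(x,\tau t).
\end{equation}

Suppose not, and take counterexamples with $\tau\to0$. The domains and matrices may vary along the sequence. Consider $v_i^k(y)=t^{-1}u_i(x+tS_xy)$. By \eqref{eq:uTheta}, \eqref{eq:mono} and \eqref{eq:holder}, these functions satisfy $v_i^k(y)\lesssim|y|$ and are equicontinuous on compact sets. Their coefficient matrices $A^k$ tend to $\mathrm{Id}$ locally uniformly. Along a subsequence, $S_x$ converges, and $v_i^k\to v_i$ locally uniformly and weakly in $W^{1,2}_{\rm loc}$. The limits are subharmonic, $v_1v_2=0$, and $v_i$ is harmonic in $\{v_i>0\}$.

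For a test function $\phi$ and $\lambda>0$, test the equation with $\phi\,(v_i^k-\lambda)^+$ and let $\lambda\to0$. We get
\[
\int\phi\,A^k\nabla v_i^k\cdot\nabla v_i^k=-\int v_i^k\,A^k\nabla v_i^k\cdot\nabla\phi .
\]
The same identity holds for $v_i$, with the identity matrix. The right-hand sides converge, so $\nabla v_i^k\to\nabla v_i$ in $L^2_{\rm loc}$. Also $\int_{B_\rho}|\nabla v_i^k|^2|y|^{1-n}\,dy\lesssim\rho^2$, by Caccioppoli's inequality. Hence the functionals $J$ converge at every radius.

By \eqref{eq:pinch} the limit functional is constant, and by \eqref{eq:jTheta} it is positive. Theorem \ref{thm:ACF} gives $v_1=a_1(y\cdot e)^+$ and $v_2=a_2(y\cdot e)^-$. Here $a_i\gtrsim c$, since $\sup_{B(x,2t)}u_i\gtrsim ct$. By uniform convergence, $B(x,t)$ is $(b,\eta)$-flat for large $k$. This contradiction proves the claim.

Now let $t_1>\dots>t_m$ be non-flat radii in $[s,\tau^2]$ with $t_{p+1}\le\tau^2t_p$. By the claim and the monotonicity of $j$,
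\[
1\gtrsim j(x,t_1/\tau)\ge(1+\tau)^{m-1}j(x,t_m/\tau)\gtrsim(1+\tau)^{m-1}c .
\]
So $m$ is bounded, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:pack}
Let $\mathcal B$ be a family of $c$-thick balls with dyadic radii at most $r_0/16$, none of which is $(b(c),\eta)$-flat. Suppose that the centers of any two balls of the same radius $t$ are at least $\varrho t$ apart. Then, for every ball $B'$,
\[
\sum_{B\in\mathcal B,\ B\subset B'}r(B)^n\le C(c,\eta,\varrho)\,r(B')^n .
\]
\end{lemma}

\begin{proof}
Fix a point $y$ and finitely many $B\in\mathcal B$ with $y\in2B$. Let $s$ be their smallest radius, and let $x\in E$ be a point of a smallest ball with $\Theta(x,s)\ge c$. Each of these balls $B$ lies in $B(x,8r(B))$, which is therefore not $(b(c),\eta/8)$-flat. By Lemma \ref{lem:count}, only boundedly many radii occur. So the balls $2B$ have bounded overlap.

Since $c\,r(B)^n\le\sigma(2B)$, the sum is at most $C(c,\eta,\varrho)\,\sigma(2B')$. If the sum is not empty, then $B'$ meets $E$, and $\sigma(2B')\lesssim r(B')^n$.
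\end{proof}

\section{A lower bound for the density}\label{sec:density}

\subsection{Balls in which the two measures are nearly proportional}

\begin{lemma}\label{lem:critical}
Given $C_1$ and $\lambda>0$, there is $\zeta>0$ with the following property. Suppose that $A$ satisfies \eqref{eq:A} with H\"older seminorm at most $\zeta$. If $Lh=0$ and $|h|\le C_1$ in $B_2$, and $\operatorname{osc}_{B_1}h\ge1/C_1$, then
\[
\HH_\infty\bigl(\{x\in\overline{B_1}:|\nabla h(x)|\le\zeta\}\bigr)\le\lambda .
\]
\end{lemma}

\begin{proof}
Counterexamples with $\zeta\to0$ subconverge in $C^1_{\rm loc}(B_2)$ to a non-constant solution of an equation with constant coefficients. The critical set of the limit is $\HH$-null. Otherwise this analytic set would contain a piece of hypersurface, and the limit would be constant by uniqueness in the Cauchy problem. The part of the critical set in $\overline{B_1}$ thus has a neighborhood of content less than $\lambda$. That neighborhood eventually contains the sets in question.
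\end{proof}

\begin{lemma}\label{lem:step}
For each $\delta>0$ there is $\gamma\in(0,r_0/16)$, depending on $\delta$ and admissible constants, with the following property. Let $B=B(x_0,s)$, where $x_0\in E$, $s\le\gamma$ and
\begin{equation}\label{eq:doubling}
\sigma(16B)\le32^{n+2}\sigma(\tfrac12B).
\end{equation}
Let $Z\subset E\cap B$ be Borel with $\sigma(Z)\ge\delta\sigma(B)$, and let $\rho:Z\to(0,2s]$. Let $\mathcal Q$ be a finite family of disjoint cubes which meet and cover $3B$, such that
\begin{equation}\label{eq:cubes}
\diam Q\le\gamma^2\bigl(\dist(x,Q)+\rho(x)\bigr)\qquad\text{for }x\in Z,\ Q\in\mathcal Q .
\end{equation}
Suppose that, for some $p\in[0,1]$,
\begin{equation}\label{eq:match}
\sum_{Q\in\mathcal Q}|\omega_1(Q)-p\,\sigma(Q)|\le\gamma^2\sigma(4B).
\end{equation}
Then $\Theta(x,4\gamma\rho(x))>\gamma\,\Theta(x_0,s)$ for some $x\in Z$.
\end{lemma}

\begin{proof}
Here the implicit constants may depend on $\delta$, but not on $\gamma$. We translate, dilate, and multiply $u_i$ and $\omega_i$ by constants, so that $B=B_1$, $\sigma(B_1)=1$ and $Lu_i=-\omega_i$. The H\"older seminorm of the new matrix is at most $\Lambda\gamma^\beta$. By \eqref{eq:doubling} and Lemma \ref{lem:density},
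\begin{equation}\label{eq:norm}
\sigma(B_{16})\lesssim1,\qquad\sup_{B_4}u_i\lesssim1\lesssim\sup_{B_1}u_i,
\end{equation}
and $\sigma(B(x,t))\lesssim t^n$ and $\sup_{B(x,t)}u_i\lesssim t$ for $x\in Z$ and $t\le1$. By \eqref{eq:cubes}, each $Q$ has diameter at most $6\gamma^2$, so $W=\bigcup_{\mathcal Q}Q$ lies in $B_4$.

Since $\sigma=-L(u_1+u_2)$, every signed measure on $B_4$ dominated by $\sigma$ belongs to $W^{-1,2}$. The potentials of such measures are thus in $W^{1,2}_{\rm loc}$.

\smallskip
\emph{Step 1: a set on which the weak type estimate holds.}
The function $h_0=u_1+u_2+P(\sigma|_{B_3})$ solves $Lh_0=0$ in $B_3$ and has bounded $L^1$ norm there. So $|\nabla h_0|\lesssim1$ in $B_2$. For $x\in Z$ and $t\le1$, it follows that
\[
\Bigl|\int_{B_3}\mathcal K_t(x,y)\,d\sigma(y)\Bigr|\le|\nabla(\varphi_t*h_0)(x)|+\frac Ct\sup_{B(x,t)}(u_1+u_2)\lesssim1 .
\]
By \eqref{eq:Kt}, $T_*(\sigma|_{B_3})+\mathcal M(\sigma|_{B_3})\lesssim1$ on $Z$. Apply Theorem \ref{thm:Tb} to a compact subset of $Z$ of measure at least $\delta/2$. We obtain $F\subset Z$ with $\sigma(F)\gtrsim1$ for which \eqref{eq:weak} holds. The measure $\sigma|_F$ has growth of degree $n$, with a controlled constant.

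\smallskip
\emph{Step 2: an approximating solution.}
Put $u=(1-p)u_1-pu_2$ and $\nu=\omega_1-p\sigma$. Then $Lu=-\nu$ and $|\nu|\le\sigma$. The function
\[
h=u+P(\nu|_W)
\]
solves $Lh=0$ in $B_3$. Let $y_Q$ be the center of $Q$, and let $\widetilde\nu=\sum_Q\nu(Q)\delta_{y_Q}$. By \eqref{eq:match}, $\|\widetilde\nu\|\lesssim\gamma^2$. Since $\nabla_2\Gamma(\cdot,y)$ is locally integrable,
\[
\|h-u\|_{L^1(B_3)}\lesssim\|\widetilde\nu\|+\sum_Q\sigma(Q)\diam Q\lesssim\gamma^2 .
\]
Hence $\|h\|_{C^{1,\beta}(B_2)}\lesssim1$. The function $u$ is uniformly H\"older continuous in $B_2$, by \eqref{eq:holder}. So $\sup_{B_1}|h-u|$ is small when $\gamma$ is small. We have $u(0)=0$, and $\sup_{B_1}|u|\gtrsim1$ by \eqref{eq:norm}, because $u_1u_2=0$. Therefore $\operatorname{osc}_{B_1}h\gtrsim1$.

\smallskip
\emph{Step 3: the gradient of $h$ on $F$.}
Suppose that the conclusion fails. Let $x\in F$ and $t=\gamma\rho(x)\le2\gamma$. Then \eqref{eq:uTheta} gives $|\nabla(\varphi_t*u)(x)|\lesssim\gamma$. Also $|\nabla(\varphi_t*h)(x)-\nabla h(x)|\lesssim\gamma^\beta$.

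By \eqref{eq:cubes}, $\diam Q\le\gamma(\dist(x,Q)+t)$. Hence
\[
\dist(x,Q)+t\gtrsim|x-y_Q|+\gamma^{-1}\diam Q .
\]
The second bound in \eqref{eq:Kt} now yields
\[
\Bigl|\int\mathcal K_t(x,y)\,d(\nu|_W-\widetilde\nu)(y)\Bigr|\lesssim\Psi(x):=\sum_Q\frac{\sigma(Q)\diam Q}{(|x-y_Q|+\gamma^{-1}\diam Q)^{n+1}} .
\]
Altogether,
\[
|\nabla h(x)|\lesssim\gamma^\beta+T_*\widetilde\nu(x)+\mathcal M\widetilde\nu(x)+\Psi(x),\qquad x\in F .
\]

The growth of $\sigma|_F$ gives $\int_F\Psi\,d\sigma\lesssim\gamma\,\sigma(W)\lesssim\gamma$. By this and \eqref{eq:weak}, we have $|\nabla h|\lesssim\gamma^\beta+\gamma^{1/2}$ on $F$ outside a set of measure $O(\gamma^{1/2})$. For small $\gamma$, the remaining set $F'$ has $\sigma(F')\gtrsim1$. So $\HH_\infty(F')\gtrsim1$, again by growth. This contradicts Lemma \ref{lem:critical} if $\gamma$ is small enough.
\end{proof}

\subsection{The choice of the ball}

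\begin{proposition}\label{prop:G}
There is a compact set $G\subset E$ with $\mu(\Rn\setminus G)\le\ve$ such that $\Theta(x,t)\approx1$ for all $x\in G$ and $0<t\le r_0$.
\end{proposition}

\begin{proof}
We shall choose admissible $\delta$, $\gamma=\gamma(\delta)$ from Lemma \ref{lem:step}, $\theta$, $N$, and $1=c_0\ge c_1\ge\dots\ge c_N>0$, in this order. It suffices to prove that
\begin{equation}\label{eq:goal}
\sigma\bigl(\{x\in E:\Theta(x,t)<c_N\text{ for some }t\le\gamma\}\bigr)\le\ve/4 .
\end{equation}
The proposition then follows from \eqref{eq:mono} and inner regularity.

If \eqref{eq:goal} fails, there are $t_{\min}>0$ and a Borel set $Z\subset E$ with $\sigma(Z)>\ve/4$, such that each $x\in Z$ has $\Theta(x,t)<c_N$ for some $t\in(t_{\min},\gamma]$. None of the estimates below depends on $Z$ or $t_{\min}$. For $0\le k\le N$, $x\in Z$ and $y\in\Rn$, define
\begin{align*}
R_k(x)&=\sup\{t\le\gamma:\Theta(x,t)<c_k\},\\
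\rho_k(y)&=\min\Bigl\{\gamma,\ \inf_{x\in Z}\bigl(|x-y|+R_k(x)\bigr)\Bigr\}.
\end{align*}
The functions $\rho_k$ are $1$-Lipschitz, and $t_{\min}\le\rho_{k+1}\le\rho_k\le\gamma$. We now discard four subsets of $Z$.

\smallskip
\emph{Step 1: points where $Z$ is sparse.}
By Besicovitch's theorem, the points $x\in Z$ such that $\sigma(Z\cap B(x,t))<\delta\sigma(B(x,t))$ for some $t\le1$ have measure at most $C\delta$. Choose $\delta$ so that this is at most $\ve/20$.

\smallskip
\emph{Step 2: the martingale.}
Take a randomly translated dyadic grid. Let $\mathcal P_k$ be the partition of $\Rn$ into the maximal half-open dyadic cubes $Q$ with $\diam Q\le\gamma^2\inf_Q\rho_k$. The partitions are nested. The cube $Q_k(x)\in\mathcal P_k$ which contains $x$ has diameter between $\gamma^2\rho_k(x)/4$ and $\gamma^2\rho_k(x)$. So the probability that
\begin{equation}\label{eq:inside}
B(x,\theta\rho_k(x))\subset Q_k(x)
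\end{equation}
fails is at most $C\theta/\gamma^2$. Choose $\theta$ small. We can then fix the grid so that the measure of the set of $x\in Z$ violating \eqref{eq:inside}, averaged over $0\le k<N$, is at most $\ve/20$.

Let $f=d\omega_1/d\sigma\in[0,1]$, and let $f_k$ be its conditional expectation on $\mathcal P_k$ with respect to $\sigma$. Then $\sum_k\|f_{k+1}-f_k\|^2_{L^2(\sigma)}\le2$. By the centered maximal theorem, the inequality
\begin{equation}\label{eq:maximal}
\int_{B(x,t)}|f_{k+1}-f_k|\,d\sigma\le\gamma^2\sigma(B(x,t))\qquad\text{for all }t>0
\end{equation}
fails on a set whose measure, averaged over $k$, is at most $C/(\gamma^4N)$. Choose $N$ so that this is at most $\ve/20$. Then there is $k<N$ for which \eqref{eq:inside} and \eqref{eq:maximal} both hold on $Z$ outside a set of measure $\ve/10$.

\smallskip
\emph{Step 3: points where the density drops abruptly.}
This step applies to every $k$, and it determines $c_{k+1}$ from $c_k$. For $\lambda\in(0,1)$, let
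\[
Y_k=\bigl\{x\in Z:\sigma(B(x,\lambda\rho_k(x)))\le\lambda^{n+3/2}\rho_k(x)^n\bigr\}.
\]
Choose points $z_q\in Z$, with $s_q=\rho_k(z_q)$, so that the balls $B(z_q,s_q/10)$ are disjoint and the balls $B(z_q,s_q/2)$ cover $Z$. We claim that
\begin{equation}\label{eq:sumsq}
\sum_qs_q^n\le C(c_k).
\end{equation}

There are boundedly many $q$ with $s_q\ge\gamma/4$. For the others, take a dyadic $t_q\in[2s_q,4s_q)$. There is $x\in Z$ with $|x-z_q|+R_k(x)<t_q<\gamma$. So $\Theta(x,t_q)\ge c_k$, and $B(z_q,t_q)$ is $c_k$-thick. If this ball is $(b(c_k),1/4000)$-flat, Lemma \ref{lem:mass} gives
\[
\sigma(B(z_q,s_q/10))\gtrsim b(c_k)\,s_q^n,
\]
and these terms are summable by disjointness. The other terms are controlled by Lemma \ref{lem:pack}. This proves \eqref{eq:sumsq}.

On $B(z_q,s_q/2)$ we have $s_q/2\le\rho_k\le2s_q$. Cover $Y_k\cap B(z_q,s_q/2)$ by $O(\lambda^{-n-1})$ balls of radius $\lambda s_q/2$ centered on this set. Summing in $q$, we get $\sigma(Y_k)\le C(c_k)\lambda^{1/2}$.

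Choose $\lambda=\lambda_k=\theta\,32^{-m}$, with an integer $m$ so large that $\sigma(Y_k)\le\ve/20$ and $C_2\theta^{-n-2}\lambda_k^{1/2}<1$. Here $C_2$ is a large admissible constant, fixed in terms of those in Lemma \ref{lem:density}. Set
\[
c_{k+1}=\min\{c_k,\ \gamma\lambda_k^{n+3/2}/C_2\}.
\]

\smallskip
\emph{Step 4: conclusion.}
Let $k$ be as in Step 2. The discarded sets have total measure at most $\ve/5$, so some $x_0\in Z$ remains. Write $\rho_0=\rho_k(x_0)$, and consider the radii $\theta\rho_0\,32^{-l}$ for $0\le l\le m$. If the mass of the corresponding balls dropped by more than $32^{n+2}$ at every step, we would have
\[
\sigma(B(x_0,\lambda_k\rho_0))\le C_2(\lambda_k/\theta)^{n+2}\rho_0^n<\lambda_k^{n+3/2}\rho_0^n .
\]
This is impossible, as $x_0\notin Y_k$. So there is $B=B(x_0,s)$ satisfying \eqref{eq:doubling}, with $2\lambda_k\rho_0\le s\le\theta\rho_0/16$. Moreover
\[
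\Theta(x_0,s)\ge\lambda_k^{n+3/2}\ge C_2\,c_{k+1}/\gamma .
\]

If $x\in Z\cap B$ and $2s\le t\le\gamma$, then \eqref{eq:mono} gives $\Theta(x,t)\gtrsim\Theta(x_0,s)$, so $\Theta(x,t)\ge c_{k+1}$. Thus $R_{k+1}\le2s$ on $Z\cap B$.

Apply Lemma \ref{lem:step} to $Z\cap B$, with $\rho=R_{k+1}$ and the cubes of $\mathcal P_{k+1}$ that meet $3B$. Condition \eqref{eq:cubes} follows from the definition of $\rho_{k+1}$, and it shows that these cubes lie in $4B$. By \eqref{eq:inside}, $f_k$ equals a constant $p$ on $4B$. So \eqref{eq:maximal} gives \eqref{eq:match}. We obtain $x\in Z\cap B$ with
\[
\Theta(x,4\gamma R_{k+1}(x))>\gamma\,\Theta(x_0,s)\ge C_2\,c_{k+1}.
\]
But \eqref{eq:mono} and the definition of $R_{k+1}$ give $\Theta(x,t)\lesssim c_{k+1}$ for all $t<R_{k+1}(x)$. For large $C_2$ this is a contradiction.
\end{proof}

\section{Construction of the chord-arc subdomains}\label{sec:cad}

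Let $G$ be given by Proposition \ref{prop:G}, and write $d(y)=\dist(y,G)$. Note that $\mu(G)\ge\ve$. By \eqref{eq:uTheta},
\begin{equation}\label{eq:linear}
\sup_{B(x,t)}u_i\approx t\qquad\text{for }x\in G,\ t\le r_0 .
\end{equation}
Every ball of radius at most $r_0$ that meets $G$ is $c$-thick, for an admissible $c$. We fix $b=b(c)$ from Lemma \ref{lem:count}. The aim of this section is the following result.

\begin{proposition}\label{prop:cad}
For $i=1,2$, there is an $M$-chord-arc domain $D_i$, with $M$ admissible, such that $G\subset\partial D_i$ and $B(x_i,1/M)\subset D_i\subset\Omega_i\cap B(x_i,M)$.
\end{proposition}

By symmetry we take $i=1$. Put $w=\min\{u_1,1\}$, so that $w\lesssim d$ everywhere. We shall use that, for $\tau>0$,
\begin{equation}\label{eq:clear}
w(y)\ge\tau d(y)>0\quad\Longrightarrow\quad\delta_{\Omega_1}(y)\ge c(\tau)\,d(y).
\end{equation}
To see this, let $\xi\in\partial\Omega_1$ be closest to $y$ and let $t=\min\{d(y),r_0\}$. If $|y-\xi|<t$, then $u_1\lesssim d(y)$ on $B(\xi,2t)$, and \eqref{eq:holder} gives $\tau\lesssim(|y-\xi|/t)^\alpha$. As $d(y)\le1/\tau$, this proves \eqref{eq:clear}.

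\subsection{Paths in superlevel sets}

\begin{lemma}\label{lem:connect}
For $\tau\in(0,1)$ there is $H=H(\tau)$ with the following property. Let $x\in G$, $s\le r_0/H$, and $y,y'\in B(x,s)$. If $u_1(y),u_1(y')\ge2\tau s$, then $y$ and $y'$ lie in the same component of $\{u_1>\tau s\}\cap B(x,Hs)$.
\end{lemma}

\begin{proof}
Take a dyadic $t_0\in[s,2s)$. Let $t_k=2^kt_0$ for $k\le m$, and $H=2^{m+1}$, where $m$ will be large. Let $V$ be the component of $\{u_1>\tau s\}\cap B(x,t_m)$ that contains $y$. Then $v=(u_1-\tau s)\chi_V$ is a non-negative subsolution in $B(x,t_m)$. The numbers $M_k=\sup_{B(x,t_k)}v$ are non-decreasing, $M_0\ge\tau s$, and $M_m\lesssim2^ms$.

Let $\eta$ be small and admissible. Call $k\in\{1,\dots,m\}$ \emph{good} if $B(x,t_k)$ is $(b,\eta)$-flat and $b\eta t_k>s$. By Lemma \ref{lem:count}, all but an admissible number of indices are good. For good $k$, fix a function $\pi$ from the definition of flatness. The set
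\[
C_k=B(x,t_k)\cap\{\pi\ge\eta t_k\}
\]
is convex, and $u_1>\tau s$ on it.

Suppose that $k$ is good and $V\cap C_k=\varnothing$. Since $V$ does not meet $\Omega_2$, the set $V\cap B(x,t_k)$ lies in the slab $\{|\pi|<\eta t_k\}$. Local boundedness of subsolutions then gives
\[
M_{k-1}\le C\eta^{1/2}M_k\le2^{-10}M_k,
\]
if $\eta$ is small enough. So this happens for at most $(m+\log_2(C/\tau))/10$ good indices. The same is true of the component $V'$ that contains $y'$. For $m$ large, some good $C_k$ meets both $V$ and $V'$. Then $V=V'$.
\end{proof}

Fix a small admissible $\tau_0\le b/8$ and let
\[
U=\{y:w(y)>\tau_0d(y)\}.
\]
This is a subset of $\Omega_1$, and $R'=\diam(U\cup G)\lesssim1$. If $\tau_0$ is small enough, then $x_1\in U$. Also, by \eqref{eq:linear} and $w\lesssim d$, there is an admissible $c'\in(0,1)$ such that
\begin{equation}\label{eq:cork}
\text{for }x\in G,\ t\le6R',\text{ there is }z\in U\cap B(x,t)\text{ with }d(z)\ge c't .
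\end{equation}
We say that $z,z'\in U$ are \emph{neighbors} if $|z-z'|\le(5/c')\min\{d(z),d(z')\}$.

\begin{lemma}\label{lem:curves}
There is an admissible $\tau_1\in(0,\tau_0]$ such that any neighbors $z,z'$ are joined by a curve contained in
\begin{equation}\label{eq:curve}
B(z,d(z)/\tau_1)\cap\{w\ge\tau_1d(z)\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $x\in G$ be closest to $z$, and let $s=(2+5/c')\,d(z)$. Then $z,z'\in B(x,s)$ and $w(z),w(z')\ge2\tau s$ for an admissible $\tau$. If $s\le r_0/H(\tau)$, use Lemma \ref{lem:connect}.

Otherwise $s\approx1$. By the maximum principle, every component of $\{u_1>\tau s\}$ contains the pole. So this set is connected. Its diameter is $\lesssim1$, because $u_1\lesssim|\cdot-x_1|^{1-n}$.
\end{proof}

Let $U^*$ be the union of all curves which start at some $z\in U$ and stay in the set \eqref{eq:curve}. Then $U\subset U^*$. Along such a curve we have $d\approx d(z)$ and $w\gtrsim d$. Thus $d\lesssim1$ on $U^*$, and $\delta_{\Omega_1}\gtrsim d$ on $U^*$ by \eqref{eq:clear}.

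\subsection{The domain and its local structure}
Let $\varpi\le1/1000$ be a small admissible number. Let $\mathcal W$ be the family of maximal closed dyadic cubes $I$ with $\diam I\le\varpi\dist(I,G)$. These cubes cover $\Rn\setminus G$, and
\[
\varpi d(y)/(2+2\varpi)\le\diam I\le\varpi d(y)\qquad\text{for }y\in I .
\]
In this subsection, distances between cubes are measured in the maximum norm. If the distance between $I,I'\in\mathcal W$ is at most their larger side, then their sides differ by a factor of at most $2$.

Let $I^*$ be the interior of $\frac98I$. Two cubes $I^*,I'^*$ intersect if $I$ and $I'$ do. Otherwise their distance is at least $\frac38\max\{\ell(I),\ell(I')\}$. Define
\[
\mathcal F=\{I\in\mathcal W:I\cap U^*\ne\varnothing\},\qquad D=\bigcup_{I\in\mathcal F}I^* .
\]
For small $\varpi$ we have $D\subset\Omega_1$. Furthermore $D\subset B(x_1,C)$, and $\delta_D\gtrsim d$ on $U^*$. In particular $\delta_D(x_1)\gtrsim1$. By \eqref{eq:cork}, $G\subset\partial D$, so $\delta_D\le d$.

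\begin{lemma}\label{lem:local}
Let $y\in I_0\in\mathcal W$, and let $Q$ be the open cube with center $y$ and side $\ell(I_0)/100$. Then $D\cap Q=D'\cap Q$, where $D'$ is empty, or $\Rn$, or the region above a Lipschitz graph with constant depending only on $n$.
\end{lemma}

\begin{proof}
If $I^*$ meets $Q$, then $\ell(I)/\ell(I_0)\in\{\frac12,1,2\}$. So the faces of $I^*$ lie on the grid of mesh $\ell(I_0)/32$. For each coordinate $k$, at most one hyperplane $\{z_k=a_k\}$ of that grid meets $Q$.

Any two cubes $I^*$ that meet $Q$ intersect, so they cannot lie on opposite sides of such a hyperplane. Hence there are signs $e_k=\pm1$ such that each $I^*\cap Q$ is the intersection of $Q$ with some of the half-spaces $\{e_k(z_k-a_k)>0\}$. A union of such intersections of half-spaces is invariant under adding the orthant $\{z:e_kz_k\ge0\text{ for all }k\}$. It is therefore of the stated form.
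\end{proof}

\subsection{The proof of Proposition \ref{prop:cad}}
We verify (C1)--(C3) for $D$.

\subsubsection*{Corkscrews}
Let $\xi\in\partial D$ and $t<\diam D$. If $d(\xi)\ge t/10$, use Lemma \ref{lem:local}. Otherwise $B(\xi,t)$ contains $B(x,t/2)$ for some $x\in G$. An interior ball is given by \eqref{eq:cork}. By \eqref{eq:linear} and the analogue of \eqref{eq:clear} for $u_2$, the set $B(x,t/2)\cap\Omega_2$ contains a ball of radius $\gtrsim t$. That ball is exterior to $D$.

\subsubsection*{Harnack chains}
If a curve lies in a ball of radius $Cs$ and $\delta_D\gtrsim s$ along it, then its endpoints are at bounded $k_D$-distance. This follows by covering the ball with boundedly many small cubes. It applies to the curves that form $U^*$. In particular, neighbors are at bounded $k_D$-distance.

Let $y,y'\in D$. If $|y-y'|$ is at most a small multiple of $d(y)$, then (C2) follows from Lemma \ref{lem:local}. So we may assume that $d(y)+d(y')\lesssim|y-y'|$.

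Choose $I\in\mathcal F$ with $y\in I^*$. At distance $s$ from $y$ along the segment to the center of $I$, we have $\delta_D\ge\delta_D(y)-s$ and $\delta_D\gtrsim s$. From the center we pass to a point of $I\cap U^*$, and from there along a curve in $U^*$ to a point $z\in U$. Thus
\[
k_D(y,z)\lesssim\log\bigl(2+d(y)/\delta_D(y)\bigr),\qquad d(z)\approx d(y),\qquad|z-y|\lesssim d(y).
\]
Choose $z'$ for $y'$ in the same way.

Let $x,x'\in G$ be closest to $z,z'$, and let $t=|z-z'|+d(z)+d(z')$. Then $|x-x'|\le t\lesssim|y-y'|$. Take the points given by \eqref{eq:cork} in the balls $B(x,2^kd(z))$, for $k\ge0$, up to the first radius that is at least $t$. Do the same for $x'$ and $z'$. Together they form a chain of neighbors from $z$ to $z'$. Its length is $\lesssim\log(2+t/\min\{d(z),d(z')\})$. Since $\delta_D\le d$, this proves (C2). It also shows that $D$ is connected.

\subsubsection*{Ahlfors regularity}
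The lower bound in (C3) follows from (C1) and the relative isoperimetric inequality. For the upper bound, let $\xi\in\partial D$. If $t$ is at most a small multiple of $d(\xi)$, use Lemma \ref{lem:local}. Otherwise $B(\xi,t)$ lies in a ball of comparable radius centered on $G$. So it suffices to estimate $\HH(\partial D\cap B(x,t))$ for $x\in G$.

Since $\Theta\approx1$ on $G$, a covering argument gives $\HH(G\cap B(x,t))\lesssim\sigma(B(x,2t))\lesssim t^n$.

The rest of $\partial D\cap B(x,t)$ is covered by the family $\mathcal E$ of cubes $I\in\mathcal W$ that meet this set. None of them belongs to $\mathcal F$, and each satisfies $\HH(\partial D\cap I)\lesssim\ell(I)^n$. Let $y_I$ be the center of $I$, and let $d_I=d(y_I)$, so that $\ell(I)\approx d_I\le2t$. It remains to show that
\begin{equation}\label{eq:last}
\sum_{I\in\mathcal E}d_I^n\lesssim t^n .
\end{equation}

As $D$ has bounded diameter, there are boundedly many $I\in\mathcal E$ with $d_I\ge r_0/64$. For the others, let $B_I$ be the ball with center $y_I$ and dyadic radius in $[2d_I,4d_I)$. It meets $G$, so it is $c$-thick. The cubes for which $B_I$ is not $(b,1/1000)$-flat satisfy \eqref{eq:last}, by Lemma \ref{lem:pack}.

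Suppose that $B_I$ is $(b,1/1000)$-flat. If $\pi(y_I)>d_I/4$, then $u_1(y_I)\ge bd_I/4$. This gives $y_I\in U$ and $I\in\mathcal F$, which is false. If $\pi(y_I)<-d_I/4$, then $B(y_I,d_I/8)\subset\Omega_2$. This is also false, because that ball meets $D$. Hence $|\pi(y_I)|\le d_I/4$, and Lemma \ref{lem:mass} gives
\[
d_I^n\lesssim\sigma(B(y_I,d_I/2)).
\]
The balls $B(y_I,d_I/2)$ have bounded overlap and lie in $B(x,Ct)$. Since $\sigma(B(x,Ct))\lesssim t^n$, we obtain \eqref{eq:last}. The proposition is proved.\qed

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The proof of Theorem \ref{thm:structure}}
Take $G$ from Proposition \ref{prop:G} and $D_1,D_2$ from Proposition \ref{prop:cad}. By \eqref{eq:ratio}, $\omega_i(B(x,t))\approx t^n$ for $x\in G$ and $t\le r_0$. The density comparison theorem \cite[Theorem 6.9]{Ma} gives $\omega_i|_G\approx\HH|_G$. In particular $\HH(G)\gtrsim\mu(G)\ge\ve$. As $G\subset\partial D_1\cap\partial D_2$, the domains $D_1,D_2$ form an $M$-pair for an admissible $M$.\qed

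\subsection{The proof of Theorem \ref{thm:single}}
Theorem \ref{thm:structure} with $\ve=\delta/2$ shows that (a) implies (b).

Conversely, let $D_1,D_2$ be an $M$-pair and let $\Sigma=\partial D_1\cap\partial D_2$. Since $\Omega_1$ and $\Omega_2$ are open and disjoint, $\Sigma\subset\partial\Omega_1\cap\partial\Omega_2$. Split $\Sigma$ into Borel sets $X_1,X_2$ such that $\omega_1\wedge\omega_2=\omega_i$ on $X_i$. One of them satisfies $\HH(X_i)\ge r^n/(2M)$. The maximum principle and Theorem \ref{thm:DJ} give
\begin{equation}\label{eq:converse}
(\omega_1\wedge\omega_2)(\Sigma)\ge\omega_i(X_i)\ge\omega^{x_i}_{D_i}(X_i)\ge c(n,\Lambda,\beta,M).
\end{equation}
This proves (a).\qed

\subsection{The proof of Theorem \ref{thm:all}}
Assume (a), and fix $B$. Then $c\,r(B)\le|x_1-x_2|\le r(B)/2$, and $\omega_i(B)\gtrsim1$. Choose $X\subset B$ such that $\omega_1\wedge\omega_2$ equals $\omega_1$ on $X$ and $\omega_2$ on $B\setminus X$. Either $\omega_1(X)>\ve\,\omega_1(B)$, or $\omega_2(B\setminus X)\ge(1-\ve')\,\omega_2(B)$. In both cases $\|\omega_1\wedge\omega_2\|$ is bounded below, uniformly in $B$. Theorem \ref{thm:single} gives an $M$-pair contained in $(M+1)B$, with $M$ independent of $B$. Applying this to $(M+1)^{-1}B$ proves (b).

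Assume (b), and apply it to $\frac14B$. By (C3), the resulting domains have diameter comparable to $r(B)$. By (C1), there are $x_i\in D_i$ with $\delta_{D_i}(x_i)\gtrsim r(B)$. Then $D_1,D_2$ is an $M'$-pair for $(x_1,x_2)$, with $M'$ independent of $B$. By \eqref{eq:converse}, $(\omega_1\wedge\omega_2)(B)\ge\delta$ for a uniform $\delta>0$.

Let $X\subset B$ satisfy $\omega_1(X)\le\frac\delta2\omega_1(B)$. Then $\omega_2(B\setminus X)\ge(\omega_1\wedge\omega_2)(B\setminus X)\ge\delta/2$. So $\omega_2(X)\le(1-\frac\delta2)\,\omega_2(B)$, and (a) holds.\qed

\subsection{The proof of Corollary \ref{cor}}
Condition (b) of Theorem \ref{thm:all} does not involve the matrix. Bi-Lipschitz maps preserve the CDC and (C1)--(C3), and they distort $\HH$ by bounded factors. The value of $r_*$ may change by a bounded factor. This is harmless, because (b) for a ball implies (b) for a bounded dilate of it, with a larger $M$.\qed

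\begin{thebibliography}{HMMTZ}

\bibitem[AH]{AH} H. Aikawa and K. Hirata, \emph{Doubling conditions for harmonic measure in John domains}, Ann. Inst. Fourier 58 (2008).

\bibitem[AKN]{AKN} M. Allen, D. Kriventsov and R. Neumayer, \emph{Rectifiability and uniqueness of blow-ups for points with positive Alt--Caffarelli--Friedman limit}, Math. Ann. (2025).

\bibitem[ACF]{ACF} H. W. Alt, L. Caffarelli and A. Friedman, \emph{Variational problems with two phases and their free boundaries}, Trans. Amer. Math. Soc. 282 (1984).

\bibitem[AGMT]{AGMT} J. Azzam, J. Garnett, M. Mourgoglou and X. Tolsa, \emph{Uniform rectifiability, elliptic measure, square functions, and $\varepsilon$-approximability via an ACF monotonicity formula}, Int. Math. Res. Not. (2023).

\bibitem[AHMMT]{AHMMT} J. Azzam, S. Hofmann, J. M. Martell, M. Mourgoglou and X. Tolsa, \emph{Harmonic measure and quantitative connectivity: geometric characterization of the $L^p$-solvability of the Dirichlet problem}, Invent. Math. 222 (2020).

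\bibitem[AMT17]{AMT17} J. Azzam, M. Mourgoglou and X. Tolsa, \emph{Mutual absolute continuity of interior and exterior harmonic measure implies rectifiability}, Comm. Pure Appl. Math. 70 (2017).

\bibitem[AMT20]{AMT20} J. Azzam, M. Mourgoglou and X. Tolsa, \emph{A two-phase free boundary problem for harmonic measure and uniform rectifiability}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem[AMTV]{AMTV} J. Azzam, M. Mourgoglou, X. Tolsa and A. Volberg, \emph{On a two-phase problem for harmonic measure in general domains}, Amer. J. Math. 141 (2019).

\bibitem[Bi]{Bi} C. J. Bishop, \emph{A characterization of Poissonian domains}, Ark. Mat. 29 (1991).

\bibitem[BCGJ]{BCGJ} C. J. Bishop, L. Carleson, J. B. Garnett and P. W. Jones, \emph{Harmonic measures supported on curves}, Pacific J. Math. 138 (1989).

\bibitem[DJ]{DJ} G. David and D. Jerison, \emph{Lipschitz approximation to hypersurfaces, harmonic measure, and singular integrals}, Indiana Univ. Math. J. 39 (1990).

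\bibitem[GT]{GT} D. Girela-Sarri\'on and X. Tolsa, \emph{The Riesz transform and quantitative rectifiability for general Radon measures}, Calc. Var. Partial Differential Equations 57 (2018).

\bibitem[GW]{GW} M. Gr\"uter and K.-O. Widman, \emph{The Green function for uniformly elliptic equations}, Manuscripta Math. 37 (1982).

\bibitem[HKM]{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Oxford University Press, 1993.

\bibitem[HLMN]{HLMN} S. Hofmann, P. Le, J. M. Martell and K. Nystr\"om, \emph{The weak-$A_\infty$ property of harmonic and $p$-harmonic measures implies uniform rectifiability}, Anal. PDE 10 (2017).

\bibitem[HM]{HM} S. Hofmann and J. M. Martell, \emph{Uniform rectifiability and harmonic measure I}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem[HMMTZ]{HMMTZ} S. Hofmann, J. M. Martell, S. Mayboroda, T. Toro and Z. Zhao, \emph{Uniform rectifiability and elliptic operators satisfying a Carleson measure condition}, Geom. Funct. Anal. 31 (2021).

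\bibitem[KPT]{KPT} C. Kenig, D. Preiss and T. Toro, \emph{Boundary structure and size in terms of interior and exterior harmonic measures in higher dimensions}, J. Amer. Math. Soc. 22 (2009).

\bibitem[Ma]{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem[MMP]{MMP} A. Merlo, M. Mourgoglou and C. Puliatti, \emph{Layer potentials for elliptic operators with DMO-type coefficients: big pieces $Tb$ theorem, quantitative rectifiability, and free boundary problems}, arXiv preprint (2025).

\bibitem[NTV]{NTV} F. Nazarov, S. Treil and A. Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces that proves a conjecture of Vitushkin}, arXiv:1401.2479.

\bibitem[PSU]{PSU} A. Petrosyan, H. Shahgholian and N. Uraltseva, \emph{Regularity of free boundaries in obstacle-type problems}, American Mathematical Society, 2012.

\bibitem[PT]{PT} M. Prats and X. Tolsa, \emph{The two-phase problem for harmonic measure in VMO}, Calc. Var. Partial Differential Equations 59 (2020).

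\bibitem[Se]{Se} S. Semmes, \emph{Analysis vs.\ geometry on a class of rectifiable hypersurfaces in $\mathbb R^n$}, Indiana Univ. Math. J. 39 (1990).

\bibitem[To]{To} X. Tolsa, \emph{Analytic capacity, the Cauchy transform, and non-homogeneous Calder\'on--Zygmund theory}, Birkh\"auser, 2014.

\end{thebibliography}

\end{document}
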